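\documentclass[11pt,a4paper,reqno,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\jr}{\langle r\rangle}

\begin{document}

\title[Magnetic virial, rigidity and soliton resolution]
{Magnetic virial identities, rigidity and soliton resolution for the
defocusing critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We consider the defocusing energy-critical wave equation in $\R^3$
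  with an electromagnetic potential of almost Coulomb decay. We prove
  that every finite energy solution, after subtraction of a free wave,
  converges in the energy space to the set of stationary solutions. No
  symmetry, smallness, non-trapping or spectral condition is assumed.
  In particular, all solutions scatter if and only if the Hamiltonian
  is nonnegative. The proof combines virial identities at a moving
  scale with a rigidity theorem: solutions with precompact trajectory
  are stationary.
\end{abstract}


\subjclass[2020]{35L71, 35B40, 35B60, 35Q60.}

\keywords{magnetic potentials, virial identities, weak dispersion,
soliton resolution, critical wave equation, unique continuation}

\maketitle

\section{Introduction}\label{sec.introd}

The subject of this paper is the long time behavior of nonlinear waves
driven by the electromagnetic Hamiltonian
\begin{equation}\label{eq.H}
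  H=-\nabla_A^2+V(x),\qquad \nabla_A=\nabla-iA,
\end{equation}
with $A:\R^3\to\R^3$ and $V:\R^3\to\R$. The equation is
\begin{equation}\label{eq.wave}
  \begin{cases}
    u_{tt}+Hu+|u|^4u=0\\
    \vec u(0)\in\HH:=\dot H^1(\R^3)\times L^2(\R^3),
  \end{cases}
\end{equation}
where $u:\R^{1+3}\to\C$ and $\vec u=(u,u_t)$. It conserves the energy
\begin{equation*}
  E(u)=\int_{\R^3}\Big(\frac12|u_t|^2+\frac12|\nabla_Au|^2
  +\frac12V|u|^2+\frac16|u|^6\Big)\,dx .
\end{equation*}

When $A\equiv0\equiv V$, solutions are global \cite{gr,ss} and scatter
to free waves \cite{bs,bg}. Behind these results are the multiplier
identities of Morawetz \cite{mor} and estimates such as
\begin{equation}\label{eq.morfree}
  \int_\R\int_{\R^3}\frac{|\nabla^\tau u|^2+|u|^6}{|x|}\,dx\,dt\leq CE(u),
\end{equation}
where $\nabla^\tau$ is the tangential gradient.

Fanelli and Vega \cite{fv} computed the corresponding virial
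identities for \eqref{eq.H}. Two terms without a sign appear. They
contain the tangential part $B_\tau$ of the magnetic field and the
radial derivative $V_r$. If $B_\tau$ and $V_r^+$ are small, the
identities give Morawetz, smoothing and Strichartz estimates for the
linear equation; see also \cite{dfvv}, and \cite{gar} for an
application to blow-up. In the linear theory, smallness can be traded
for a spectral condition by means of resolvent estimates
\cite{egs,da}. These estimates do not apply to large solutions of
\eqref{eq.wave}, for which the sign in the virial identity has remained
the basic tool.

For large potentials, the expected behavior of \eqref{eq.wave} is
soliton resolution: a solution should split into free radiation and a
stationary state. Jia, Liu and Xu \cite{jlx} proved this for
$A\equiv0$, radial $V$ and real radial data, by the channel of energy
method of Duyckaerts, Kenig and Merle \cite{dkm1}; see also
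\cite{jlsx1}. Without symmetry, Jia, Liu, Schlag and Xu \cite{jlsx2}
described the set of data which converge to a given stationary state.
As far as we know, the behavior of arbitrary nonradial solutions has
been open, even for $A\equiv0$ and $0\leq V\in C_c^\infty$. The
difficulty is that, without radial symmetry, there is an infinite
dimensional family of waves which radiate no energy outside a given
light cone \cite{cl}.

Our purpose is to prove the resolution for all data, and for all
potentials with the decay considered in \cite{fv}, whatever their size.

\begin{definition}\label{def.B}
  We write $r=|x|$, $\jr=(1+r^2)^{1/2}$, $\Box=\partial_t^2-\Delta$ and
  \begin{equation*}
    B_{jk}=\partial_kA^j-\partial_jA^k,\qquad B_\tau=\frac xrB,\qquad
    \nabla_A^r=\frac xr\cdot\nabla_A,\qquad
    \nabla_A^\tau=\nabla_A-\frac xr\nabla_A^r .
  \end{equation*}
  We also use the abbreviation $|\partial w|=|w_t|+|\nabla w|+|w|/r$.
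  A \emph{free wave} is a solution of $\Box z=0$ with
  $\vec z\in C(\R;\HH)$.
\end{definition}

The following two assumptions are in force in the whole paper.

{\bf (H1)} $A$ is of class $C^1$, $\operatorname{div}A=0$, and $V$ is
measurable.

{\bf (H2)} For some $C>0$ and $0<\epsilon<\frac14$,
\begin{equation}\label{eq.decay}
  |A|\leq C\jr^{-1-\epsilon},\qquad |B|+|V|\leq C\jr^{-2-\epsilon}.
\end{equation}

Thus $H=-\Delta+\PP$, where
\begin{equation}\label{eq.P}
  \PP w=2iA\cdot\nabla w+(|A|^2+V)w,\qquad
  |\PP w|\lesssim\jr^{-1-\epsilon}\big(|\nabla w|+|w|/r\big).
\end{equation}
Solutions of \eqref{eq.wave} are understood in the usual class
$\vec u\in C_t\HH$, $u\in L^5_{t,\rm loc}L^{10}_x$. They exist for all
times (Lemma \ref{lem.cauchy}).

\subsection{Magnetic virial identities}\label{subsec.virial}
We use the virial identity in a form which separates incoming from
outgoing waves, and in which the multiplier may depend on time. For
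$\kappa\in\{0,1\}$ put
\begin{equation*}
  \ell_\pm w=w_t\pm\Big(\nabla_A^rw+\frac wr\Big),\quad
  p_\pm=\frac12|\ell_\pm w|^2,\quad
  q_1=\frac12|\nabla_A^\tau w|^2,\quad q_2=\frac\kappa6|w|^6 .
\end{equation*}
The density $p_+$ measures incoming waves, and $p_-$ outgoing ones.

\begin{theorem}[Incoming and outgoing virial]\label{thm.virial}
  Let $\vec w\in C_t\HH$, $w\in L^5L^{10}$ solve
  $w_{tt}+Hw+\kappa|w|^4w=F\in L^1L^2$ on a bounded time interval. Let
  $\chi(t,r)$ be bounded and Lipschitz, with $\chi(t,0)=0$, and set
  \begin{equation*}
    \Theta_\pm(t)=\int_{\R^3}\chi\,(p_\pm+q_1+q_2)\,dx .
  \end{equation*}
  Then $\Theta_\pm$ is absolutely continuous and
  \begin{equation}\label{eq.virial}
    \pm\dot\Theta_\pm+\DD_\pm=\RR_\pm,
  \end{equation}
  where
  \begin{align*}
    \DD_\pm&=\int(\chi_r\mp\chi_t)p_\pm
    +\Big(\frac{2\chi}r-\chi_r\mp\chi_t\Big)q_1
    +\Big(\frac{4\chi}r-\chi_r\mp\chi_t\Big)q_2\,dx,\\
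    \RR_\pm&=\int\chi\Big(\pm\Re\big[(F-Vw)\overline{\ell_\pm w}\big]
    -\Im\big[wB_\tau\cdot\overline{\nabla_Aw}\big]\Big)\,dx .
  \end{align*}
\end{theorem}

The sum of the two identities is a Morawetz identity of the type
studied in \cite{fv}. For $A\equiv0\equiv V$, the splitting is the one
in the inward/outward energy theory of Shen \cite{sh}. We do not try to
absorb $\RR_\pm$ into $\DD_\pm$, which is the step that requires
smallness. We choose instead a multiplier that is small near the
potential, at a scale which grows linearly in time. Then $\RR_\pm$
becomes integrable in time.

\subsection{Weak dispersion and rigidity}\label{subsec.weak}
The first application isolates the part of the solution which does not
disperse.

\begin{theorem}[Weak dispersion]\label{thm.weak}
  For every solution $u$ of \eqref{eq.wave} there is a free wave $u_L$
  such that
  \begin{equation}\label{eq.weak}
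    \limsup_{t\to+\infty}\int_{r\geq\lambda}|\partial(u-u_L)(t)|^2\,dx
    \leq C\lambda^{-\epsilon},\qquad\lambda\geq1,
  \end{equation}
  with $C$ depending only on $A$, $V$ and $E(u)$. Moreover, the set
  $\{\vec u(t)-\vec u_L(t):t\geq0\}$ is precompact in $\HH$, and the set
  of its limit points as $t\to+\infty$ is invariant under the flow of
  \eqref{eq.wave}.
\end{theorem}

The next result takes the place of the non-trapping condition. It is
the core of the paper.

\begin{theorem}[Rigidity]\label{thm.rigid}
  Let $U$ be a solution of \eqref{eq.wave} such that
  $\{\vec U(t):t\in\R\}$ is precompact in $\HH$. Then $U_t\equiv0$.
\end{theorem}

\subsection{Soliton resolution and scattering}\label{subsec.res}
Let
\begin{equation*}
  \Sigma=\{\phi\in\dot H^1(\R^3):H\phi+|\phi|^4\phi=0\}
\end{equation*}
be the set of stationary solutions. Our main result is the following.

\begin{theorem}[Soliton resolution]\label{thm.main}
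  Assume {\rm(H1), (H2)}. For every solution $u$ of \eqref{eq.wave}
  there are a free wave $u_L$ and a compact connected set
  $\Sigma_u\subset\Sigma$ such that
  \begin{equation}\label{eq.main}
    \lim_{t\to+\infty}\ \inf_{\phi\in\Sigma_u}
    \big\|\vec u(t)-\vec u_L(t)-(\phi,0)\big\|_{\HH}=0 .
  \end{equation}
  The same holds as $t\to-\infty$.
\end{theorem}

We say that $u$ \emph{scatters} if $\vec u(t)-\vec u_L(t)\to0$ in $\HH$
for some free wave $u_L$.

\begin{corollary}[Scattering]\label{cor.scat}
  All solutions of \eqref{eq.wave} scatter if and only if $H\geq0$. In
  particular, if $V\geq0$, they scatter for every magnetic potential
  satisfying {\rm(H1), (H2)}.
\end{corollary}

\begin{remark}
  If $A\equiv0$ and $u$ is real, then $\Sigma_u$ consists of real
  functions. If the real stationary solutions are finitely many, $u-u_L$
  therefore converges to one of them. In general we do not claim that
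  $\Sigma_u$ is a single point, and we obtain no rate of convergence.
  Zero is allowed to be an eigenvalue or a resonance of $H$.
\end{remark}

\begin{remark}
  The proof of Theorem \ref{thm.rigid} uses all the exterior cones at
  once. The obstructions to the decay of a nonradiating wave are
  multipoles which are polynomial in time. Those that stay bounded are
  static, and so they are absent from $U_t$. Hence $U_t$ vanishes to
  infinite order at spatial infinity, and a Carleman inequality shows
  that it is zero.

  Stationarity to all orders at infinity, followed by unique
  continuation, is the scheme used by Alexakis and Schlue \cite{as} for
  time-periodic vacuum spacetimes; see also \cite{ass}. Here there is no
  periodicity, and no expansion at infinity is assumed. Obtaining
  regularity from compactness before applying unique continuation is an
  idea from control theory \cite{dlz,lau}. For the focusing equation,
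  solutions that are compact up to symmetries are studied in
  \cite{dkm2}, and resolution along a sequence of times is proved in
  \cite{djkm}.
\end{remark}

\section{Virial identities: proof of Theorem \ref{thm.virial}}
\label{sec.vir}

\begin{proof}[{\bf Proof of Theorem \ref{thm.virial}}]
Suppose first that $w$ is smooth and compactly supported in $x$. For
$\psi=rw$ the equation reads
\begin{equation*}
  (\partial_t-\nabla_A^r)(\partial_t+\nabla_A^r)\psi
  -r^{-2}\Delta^A_{S^2}\psi+\kappa r^{-4}|\psi|^4\psi=r(F-Vw),
\end{equation*}
where $\Delta^A_{S^2}$ is the spherical Laplacian built from
$r\nabla_A^\tau$. Multiply by the conjugate of
$(\partial_t+\nabla_A^r)\psi=r\ell_+w$, take real parts and integrate on
$S^2$. In the angular term we integrate by parts and use
$[r\nabla_A^\tau,\nabla_A^r]=-irB_\tau$. With the notation
$[f]=\int_{|x|=r}f\,d\sigma$, the result is
\begin{multline}\label{eq.local}
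  (\partial_t-\partial_r)[p_+]+(\partial_t+\partial_r)[q_1+q_2]
  +\frac2r[q_1]+\frac4r[q_2]\\
  =\Big[\Re\big((F-Vw)\overline{\ell_+w}\big)
  -\Im\big(wB_\tau\cdot\overline{\nabla_Aw}\big)\Big].
\end{multline}
Multiplying by $\chi$ and integrating in $r$ gives \eqref{eq.virial}
with the upper sign. The lower sign follows by reversing time.

For general $w$, take smooth compactly supported approximations of
$\vec w$ at one time and of $\Box w\in L^1L^2$. The corresponding
solutions converge in $C_t\HH\cap L^5L^{10}$ by \eqref{eq.stri} below.
By Hardy's inequality, every term of the integrated identity passes to
the limit.
\end{proof}

We now fix the multiplier. For $\lambda\geq1$ let
\begin{equation}\label{eq.chi}
  \chi_\lambda(r)=\min\Big\{\frac{r+r^{3/2}}{\lambda+\lambda^{3/2}},1\Big\}
  \lesssim\min\Big\{\frac\jr\lambda,1\Big\}^{3/2}.
\end{equation}
We denote by $\Theta_\pm^\lambda$ the corresponding quantities.

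\begin{lemma}\label{lem.sign}
  Let $\chi=\chi_{\lambda(t)}$, with $\lambda(t)\geq1$ and
  $|\dot\lambda|\leq\frac16$. Then the coefficients in $\DD_\pm$ are
  nonnegative. Those of $p_\pm$ and $q_1$ are at least $\chi/(4r)$ on
  $\{r<\lambda(t)\}$. Moreover,
  \begin{equation}\label{eq.Rbound}
    |\RR_\pm|\lesssim\int\chi\big(|F|+\jr^{-2-\epsilon}|w|\big)
    |\partial w|\,dx .
  \end{equation}
  If $F=0$, then
  $|\RR_\pm|\lesssim\lambda(t)^{-1-\epsilon}\|\vec w(t)\|_\HH^2$.
\end{lemma}

\begin{proof}
  For $r<\lambda$ we have $\chi/r\leq\chi_r\leq3\chi/(2r)$ and
  $|\chi_t|\leq\frac32|\dot\lambda|\chi/\lambda\leq\chi/(4r)$. For
  $r>\lambda$ both derivatives vanish. This gives the claims on
  $\DD_\pm$. The bounds on $\RR_\pm$ follow from \eqref{eq.decay} and
  $\chi_\lambda\jr^{-1-\epsilon}\lesssim\lambda^{-1-\epsilon}$.
\end{proof}

The density $e(w)=p_++p_-+q_1$ controls $|\partial w|^2$ in the
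following sense.

\begin{lemma}\label{lem.hardy}
  Let $\vec w\in\HH$ and $\lambda\geq1$. Then
  \begin{equation}\label{eq.hardyin}
    \int_{r<\lambda}\frac{\chi_\lambda}r|\partial w|^2\,dx\lesssim
    \int_{r<\lambda}\frac{\chi_\lambda}r\,e(w)\,dx .
  \end{equation}
  Suppose that $\lambda$ is dyadic, that $\|\vec w\|_\HH^2\leq K$, and
  that $\int_{r\geq\mu}e(w)\leq K\mu^{-\epsilon}$ for all dyadic
  $\mu\in[1,\lambda]$. Then
  $\int_{r\geq\lambda}|\partial w|^2\lesssim K\lambda^{-\epsilon}$.
\end{lemma}

\begin{proof}
  Since $|A|\lesssim1/r$, we have
  $|\partial w|^2\lesssim e(w)+|w|^2/r^2$. Let $m(r)=[|w|^2]^{1/2}$.
  Then $m(0)=0$ and $|m'|^2\leq[p_++p_-]$. Inequality
  \eqref{eq.hardyin} follows from Hardy's inequality
  $\int_0^\lambda r^{b-2}m^2\lesssim\int_0^\lambda r^b|m'|^2$ with $b=0$
  and $b=\frac12$.

  In the second case, $m(1)^2\lesssim K$ and
  $m(2\mu)\leq m(\mu)+(K\mu^{1-\epsilon})^{1/2}$. Hence
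  $m(\lambda)^2\lesssim K\lambda^{1-\epsilon}$. We conclude by
  $\int_\lambda^\infty m^2r^{-2}\leq2m(\lambda)^2/\lambda
  +4\int_\lambda^\infty|m'|^2$.
\end{proof}

\section{Weak dispersion: proof of Theorem \ref{thm.weak}}\label{sec.weak}

\subsection{The Cauchy problem}
We use three known facts. The first is the Strichartz estimate
\cite{gv}
\begin{equation}\label{eq.stri}
  \|\vec z\|_{L^\infty\HH}+\|z\|_{L^5L^{10}}+\|z\|_{L^4L^{12}}
  \lesssim\|\vec z(t_0)\|_\HH+\|\Box z\|_{L^1L^2}.
\end{equation}

The second is that $\Box v+|v|^4v=0$ is globally well posed in $\HH$,
and that $\|v\|_{L^5(\R;L^{10})}$ is bounded by a function of the energy
\cite{ss,bg}. The proofs apply to complex valued solutions; see also
\cite{nak}. The same then holds for
\begin{equation}\label{eq.forced}
  \Box v+|v|^4v=F\in L^1(\R;L^2),
\end{equation}
with a bound that also depends on $\|F\|_{L^1L^2}$. To see this, split
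$\R$ into finitely many intervals on which $F$ is small, and apply the
usual stability argument based on \eqref{eq.stri}. In particular, $v$
belongs to $L^4L^{12}$ and scatters.

The third is the existence of the radiation field
\cite[Theorem 2.1]{dkm3}, which goes back to \cite{fr}. For each free
wave $z$ there is $G\in L^2(\R\times S^2)$ such that, as $t\to+\infty$,
\begin{equation}\label{eq.rad}
  z_t+\frac1rG\Big(r-t,\frac xr\Big),\quad
  z_r-\frac1rG\Big(r-t,\frac xr\Big),\quad\nabla^\tau z,\quad\frac zr
  \quad\longrightarrow\ 0\quad\text{in }L^2(\R^3).
\end{equation}
The map $z\mapsto G$ is bijective, and $\|\vec z\|_\HH^2=2\|G\|_{L^2}^2$.
Also, $\|z(t)\|_{L^6}\to0$, by density and the decay of smooth waves.

\begin{lemma}\label{lem.cauchy}
  Solutions of \eqref{eq.wave} are global and bounded in $\HH$. With
  constants depending only on $A$, $V$ and the energies, they have the
  following properties.

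  {\rm(i)} For each $t_0$, the $L^5L^{10}$ and $L^4L^{12}$ norms of $u$
  on $\{|t-t_0|\leq1\}$ and on $\{r>|t-t_0|\}$ are bounded. On the
  latter set, $u$ agrees with a solution of \eqref{eq.forced}.

  {\rm(ii)} The flow is continuous from $\HH$ to
  $C([-T,T];\HH)\cap L^5([-T,T];L^{10})$. If $u,\tilde u$ are solutions,
  $R\geq1$ and $|t-t'|\leq1$, then
  \begin{equation}\label{eq.lip}
    \|\partial(u-\tilde u)(t)\|_{L^2(r<R)}\leq
    C_R\|\partial(u-\tilde u)(t')\|_{L^2(r<R+2)} .
  \end{equation}
\end{lemma}

\begin{proof}
  Local existence follows from \eqref{eq.stri} and \eqref{eq.P}. Since
  $A\in L^3$ and $V\in L^{3/2}$, the energy bounds $\|\vec u\|_\HH$. Thus
  $\PP u$ is bounded in $L^\infty L^2$. The bound for \eqref{eq.forced}
  gives the estimate on unit intervals, hence global existence. By
  \eqref{eq.P}, $F=-1_{\{r>|t-t_0|\}}\PP u$ is bounded in $L^1L^2$, and
  (i) follows from finite speed of propagation.

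  The difference $d=u-\tilde u$ solves a real-linear equation
  $\Box d+\PP d=O((|u|+|\tilde u|)^4|d|)$. Apply \eqref{eq.stri} on short
  intervals where the $L^5L^{10}$ norms of $u$ and $\tilde u$ are small.
  This gives Lipschitz dependence on the data. Cutting off the data of
  the linear equation gives \eqref{eq.lip}.
\end{proof}

\subsection{Proof of \eqref{eq.weak}}
Here $\kappa=1$ and $F=0$.

{\bf Step 1: the incoming energy.} Apply \eqref{eq.virial} on $[0,T]$
with $\lambda(t)=\lambda+(T-t)/6$. By Lemma \ref{lem.sign},
\begin{equation*}
  \Theta_+^\lambda(T)\leq\Theta_+^{\lambda+T/6}(0)+C\lambda^{-\epsilon}.
\end{equation*}
The first term on the right tends to zero as $T\to\infty$, by dominated
convergence. Hence
\begin{equation}\label{eq.in}
  \limsup_{t\to+\infty}\Theta_+^\lambda(t)\leq C\lambda^{-\epsilon}.
\end{equation}
Since $\lambda$ is arbitrary, for every $\theta>0$ we get
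\begin{equation}\label{eq.in2}
  \int_{r\geq\theta t}(p_++q_1+q_2)(t)\,dx\to0\qquad(t\to+\infty).
\end{equation}

{\bf Step 2: the radiation.} By Lemma \ref{lem.cauchy}(i), for each
$t_0\geq0$ the solution is asymptotic to a free wave in
$\{r>t-t_0\}$. The radiation fields of these waves are compatible on
the sets $(-t_0,\infty)\times S^2$, and their $L^2$ norms there are
bounded independently of $t_0$. They define a function
$G\in L^2(\R\times S^2)$. Let $u_L$ be the associated free wave, and put
$v=u-u_L$. Then
\begin{equation}\label{eq.cone}
  \|\nabla_{t,x}v(t)\|_{L^2(r>t-t_0)}\to0\qquad\text{for every }t_0\geq0.
\end{equation}

{\bf Step 3: the region $r\geq\theta t$.} We claim that
\begin{equation}\label{eq.self}
  \|\partial v(T)\|_{L^2(r\geq2\theta T)}\to0\quad(T\to+\infty),
  \qquad\text{for every }\theta\in(0,\tfrac12).
\end{equation}
The argument is of channel of energy type, in the spirit of
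\cite{djkm}. Below, $o(1)$ refers to $T\to\infty$.

By \eqref{eq.in2} and \eqref{eq.rad}, $v(T)=o(1)$ in
$L^6(r\geq\theta T/2)$. Use H\"older's inequality for $r\leq T$, and
\eqref{eq.cone} with Hardy's inequality for $r\geq T$. This shows that
$v(T)/r=o(1)$ in $L^2(r\geq\theta T/2)$. By \eqref{eq.in2} again,
$v_t+v_r$ and $\nabla^\tau v$ are $o(1)$ in the same space at time $T$.

Let $\zeta$ be a radial cutoff, equal to $1$ for $\theta\leq r\leq1$ and
supported in $\theta/2\leq r\leq2$. Let $z$ be the free wave with
$\vec z(T)=\zeta(x/T)\vec v(T)$. Put
\begin{equation*}
  \sigma=t-(1-\theta)T,\qquad\Gamma=\{t\geq T,\ r>\sigma\}
  \subset\{r>\theta t\}.
\end{equation*}
By \eqref{eq.in2} and Lemma \ref{lem.cauchy}(i),
\begin{equation*}
  \|u\|_{L^5L^{10}(\Gamma)}\leq\|u\|_{L^\infty L^6(\Gamma)}^{1/5}
  \|u\|_{L^4L^{12}(\Gamma)}^{4/5}=o(1).
\end{equation*}
Also $\|\PP u\|_{L^1L^2(\Gamma)}\lesssim(\theta T)^{-\epsilon}$. Hence
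$\Box v=o(1)$ in $L^1L^2(\Gamma)$. The energy inequality for $v-z$ in
$\Gamma$, together with \eqref{eq.cone}, gives
\begin{equation}\label{eq.zsmall}
  \limsup_{t\to+\infty}\|\partial z(t)\|_{L^2(r>\sigma)}=o(1).
\end{equation}

Now form $p_\pm$ and $q_1$ for $z$, with $A=0$, and set
\begin{equation*}
  N(t)=\int_{r>\sigma}\big\{(r-\sigma)(p_-+q_1)-(r+\sigma)(p_++q_1)\big\}\,dx.
\end{equation*}
For smooth $z$, identity \eqref{eq.local} and its time reversal give
$\dot N=4\sigma[p_+](t,\sigma)\geq0$. By density, $N$ is nondecreasing.
On the support of $z$ we have $r-\sigma\leq2T$, so \eqref{eq.zsmall}
implies $N(T)\leq o(T)$. On the other hand,
\begin{equation*}
  N(T)\geq\theta T\int_{r>2\theta T}p_-\,dx-3T\int(p_++q_1)\,dx ,
\end{equation*}
and the last integral is $o(1)$. Thus $\int_{r>2\theta T}p_-=o(1)$ at
time $T$. With \eqref{eq.cone} for $r\geq T$, this proves
\eqref{eq.self}.

{\bf Step 4: the outgoing energy.} Put $E_-=2\|G\|_{L^2}^2$. By
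\eqref{eq.self} and \eqref{eq.rad}, for small $\theta>0$,
\begin{equation}\label{eq.outlim}
  \int_{r\geq\theta t}(p_-+q_1+q_2)(t)\,dx\to E_- .
\end{equation}
Apply \eqref{eq.virial} on $[t_0,T]$ with
$\lambda(t)=\lambda+(t-t_0)/6$. We get
$\Theta_-^\lambda(t_0)\leq\Theta_-^{\lambda(T)}(T)+C\lambda^{-\epsilon}$.
For large $T$, the region $r\leq\theta T$ contributes $O(\theta^{3/2})$
to $\Theta_-^{\lambda(T)}(T)$. Letting $T\to\infty$ and then
$\theta\to0$, we obtain
\begin{equation}\label{eq.out}
  \Theta_-^\lambda(t_0)\leq E_-+C\lambda^{-\epsilon}.
\end{equation}
By \eqref{eq.in}, \eqref{eq.outlim} and \eqref{eq.out}, the upper limit
of $\int_{\lambda\leq r\leq\theta t}e(u)$ is $O(\lambda^{-\epsilon})$.
The free wave has vanishing energy in this region. Using
\eqref{eq.self} for $r\geq\theta t$, we conclude that
$\limsup\int_{r\geq\lambda}e(v)\lesssim\lambda^{-\epsilon}$. Lemma
\ref{lem.hardy} now gives \eqref{eq.weak}.

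\subsection{Compactness}
Let $t_n\to+\infty$ and $u_n=u(t_n+\cdot)$. Along a subsequence,
$\vec u_n(t)\rightharpoonup\vec U(t)$ in $\HH$ for every $t$. By Lemma
\ref{lem.cauchy}(i) and Rellich's theorem, $U$ is a solution of
\eqref{eq.wave}. We show that the convergence is locally strong. The
point is that the terms $\RR_\pm$ are weakly continuous.

Fix $\lambda_0\geq1$ and $S>1$. Put $\lambda(t)=\lambda_0+|t|/6$,
$J_+=[-S,1]$, $J_-=[-1,S]$ and $E_+=0$. Both $u_n$ and $U$ satisfy
\begin{equation}\label{eq.both}
  \Theta_\pm(\pm1)+\int_{J_\pm}\DD_\pm\,dt
  =\Theta_\pm(\mp S)+\int_{J_\pm}\RR_\pm\,dt .
\end{equation}
For each $t$, $\jr^{-2-\epsilon}u_n(t)$ converges strongly in $L^2$.
Hence $\int\RR_\pm[u_n]\to\int\RR_\pm[U]$. By \eqref{eq.in} and
\eqref{eq.out},
\begin{equation*}
  \limsup_n\Theta_\pm[u_n](\mp S)\leq E_\pm+CS^{-\epsilon}.
\end{equation*}
By \eqref{eq.outlim} and weak lower semicontinuity on bounded sets,
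\begin{equation*}
  \liminf_n\Theta_\pm[u_n](\pm1)\geq E_\pm+\Theta_\pm[U](\pm1).
\end{equation*}
Subtract the two identities \eqref{eq.both}, use lower semicontinuity
of the integral of $\DD_\pm$ over $J_\pm\setminus[-1,1]$, and let
$S\to\infty$. We find
\begin{equation*}
  \limsup_n\int_{-1}^1\DD_\pm[u_n]\,dt\leq\int_{-1}^1\DD_\pm[U]\,dt .
\end{equation*}
Each of the three terms of $\DD_\pm$ is lower semicontinuous, so each
of them converges. By Lemma \ref{lem.sign}, $\ell_\pm u_n$ and
$\nabla_A^\tau u_n$ converge strongly in
$L^2([-1,1]\times\{r<\lambda_0\})$. By \eqref{eq.hardyin},
$\partial(u_n-U)\to0$ in the same space.

Since $\lambda_0$ is arbitrary, \eqref{eq.lip} shows that
$\partial(u_n-U)(t)\to0$ in $L^2_{\rm loc}$ for every $t$. Together with
\eqref{eq.weak} and the local decay of $u_L$, this gives
\begin{equation*}
  \vec u(t_n+t)-\vec u_L(t_n+t)\to\vec U(t)\quad\text{in }\HH,
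  \qquad t\in\R .
\end{equation*}
Precompactness and invariance follow, and Theorem \ref{thm.weak} is
proved. \hfill$\square$

\section{Rigidity: proof of Theorem \ref{thm.rigid}}\label{sec.rigid}

We measure decay uniformly in time. For dyadic $\mu\geq2$ let
\begin{equation*}
  Q(t_0,\mu)=\{|t-t_0|\leq\mu,\ \mu\leq r\leq2\mu\},
\end{equation*}
and let $Q(t_0,1)=\{|t-t_0|\leq1,\ r\leq2\}$. With suprema taken over
all these boxes $Q=Q(t_0,\mu)$, define
\begin{align*}
  \|w\|_{X_\gamma}&=\sup_Q\mu^\gamma\big(\|\partial w\|_{L^\infty L^2(Q)}
  +\|w\|_{L^5L^{10}(Q)}\big),\\
  \|F\|_{Y_\gamma}&=\sup_Q\mu^\gamma\|F\|_{L^1L^2(Q)} .
\end{align*}

\begin{lemma}\label{lem.boxes}
  {\rm(i)} If $F=\Box w$ or $F=w_{tt}+Hw$, then
  \begin{equation}\label{eq.locstri}
    \|w\|_{X_\gamma}\lesssim\sup_Q\mu^{\gamma-1/2}\|\partial w\|_{L^2(Q)}
    +\|F\|_{Y_\gamma}.
  \end{equation}

  {\rm(ii)} Let $\alpha+\beta=2\gamma>0$, $a>1+2\gamma$ and
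  $\lambda(t)=\lambda_0+\nu|t-t_0|$, with $\lambda_0\geq1$ and
  $0<\nu\leq1$. Then
  \begin{equation}\label{eq.sum}
    \iint\min\Big\{\frac\jr{\lambda(t)},1\Big\}^a|F||\partial w|\,dx\,dt
    \leq C_{a,\gamma,\nu}\,\lambda_0^{-2\gamma}
    \|F\|_{Y_\beta}\|w\|_{X_\alpha}.
  \end{equation}
\end{lemma}

\begin{proof}
  For (i), apply \eqref{eq.stri} to $\zeta w$, where $\zeta$ is a
  space-time cutoff adapted to $Q$. We have
  $\Box(\zeta w)=\zeta F+O(\mu^{-1}|\partial w|)$ on a bounded number of
  neighboring boxes.

  For (ii), the box $Q(t_0+2j\mu,\mu)$ contributes at most
  \begin{equation*}
    C\min\Big\{\frac\mu{\lambda_0+\nu|j|\mu},1\Big\}^a\mu^{-2\gamma}
    \|F\|_{Y_\beta}\|w\|_{X_\alpha}.
  \end{equation*}
  The sum of the first factor over $j\in\mathbb Z$ is
  $O(\min\{\mu/\lambda_0,1\}^{a-1})$. We then sum over $\mu$, using
  $a-1>2\gamma>0$.
\end{proof}

In the rest of this section $U$ is as in Theorem \ref{thm.rigid}, and
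constants may depend on $U$.

\subsection{Initial decay and regularity}
Apply \eqref{eq.virial} to $U$ with $\lambda(t)=\lambda+|t-t_0|/6$, on
$(-\infty,t_0]$ for the upper sign and on $[t_0,\infty)$ for the lower
one. By precompactness, $\Theta_\pm(t)\to0$ as $|t|\to\infty$. Hence
$\Theta_\pm^\lambda(t_0)\lesssim\lambda^{-\epsilon}$, and Lemma
\ref{lem.hardy} gives
\begin{equation}\label{eq.Udecay}
  \sup_t\big(\|\partial U(t)\|_{L^2(r\geq\lambda)}
  +\|U(t)\|_{L^6(r\geq\lambda)}\big)\lesssim\lambda^{-\epsilon/2}.
\end{equation}
By Lemma \ref{lem.cauchy}(i), $U$ is bounded in $L^4L^{12}$ on the
boxes. Interpolating with \eqref{eq.Udecay}, we get $U\in X_{\gamma_0}$
with $\gamma_0=\epsilon/10$. By H\"older's inequality and \eqref{eq.P},
\begin{equation}\label{eq.gain}
  \||U|^4w\|_{Y_{\gamma+4\gamma_0}}+\|\PP w\|_{Y_{\gamma+4\gamma_0}}
  \lesssim\|w\|_{X_\gamma}.
\end{equation}

\begin{lemma}\label{lem.reg}
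  The function $U_t$ belongs to $X_{\gamma_0}$.
\end{lemma}

\begin{proof}
  For $0<\delta\leq1$ let $w=U(\cdot+\delta)-U\in X_{\gamma_0}$. Then
  $\|w\|_{L^\infty L^2}\lesssim\delta$, and $w_{tt}+Hw=F$ with
  $|F|\lesssim(|U|^4+|U(\cdot+\delta)|^4)|w|$. Put
  $\widetilde F=|F|+\jr^{-2-\epsilon}|w|$. We claim that for each
  $\eta>0$,
  \begin{equation}\label{eq.small}
    \|\widetilde F\|_{Y_{\gamma_0}}\leq\eta\|w\|_{X_{\gamma_0}}+C_\eta\delta,
  \end{equation}
  with $C_\eta$ independent of $\delta$.

  On boxes of large size $\mu$, this follows from the extra factor
  $\mu^{-4\gamma_0}$ in \eqref{eq.gain}. On boxes of bounded size we use
  compactness. By Lemma \ref{lem.cauchy}(ii), the time translates of $U$
  are precompact in $L^5([-T,T];L^{10})$ for each $T$. Hence
  $U1_{\{|U|>K\}}$ is uniformly small in $L^5L^{10}$ on these boxes, if
  $K$ is large. The remaining part of $\widetilde F$ is at most
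  $C_K|w|$. This proves \eqref{eq.small}.

  Now apply \eqref{eq.virial} to $w$, with $\kappa=0$ and
  $\lambda(t)=2\mu+|t-t_0|/6$. We integrate over $(-\infty,t_0+\mu]$ for
  the upper sign and over $[t_0-\mu,\infty)$ for the lower one. The
  terms at infinity vanish, because $w\in X_{\gamma_0}$ and
  $\lambda(t)\to\infty$. By Lemma \ref{lem.sign}, \eqref{eq.hardyin} and
  \eqref{eq.sum} with $a=\frac32$,
  \begin{equation*}
    \mu^{-1}\|\partial w\|^2_{L^2(Q(t_0,\mu))}
    \lesssim\int_{t_0-\mu}^{t_0+\mu}(\DD_++\DD_-)\,dt
    \lesssim\mu^{-2\gamma_0}\|\widetilde F\|_{Y_{\gamma_0}}
    \|w\|_{X_{\gamma_0}} .
  \end{equation*}
  By \eqref{eq.locstri} and Young's inequality,
  $\|w\|_{X_{\gamma_0}}\lesssim\|\widetilde F\|_{Y_{\gamma_0}}$. Taking
  $\eta$ small in \eqref{eq.small} gives
  $\|w\|_{X_{\gamma_0}}\lesssim\delta$. We divide by $\delta$ and let
  $\delta\to0$.
\end{proof}

\subsection{Decay to infinite order}
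The following lemma concerns the free wave operator only. The static
multipole $r^{-l-1}Y_l$, where $Y_l$ is a spherical harmonic of degree
$l$, decays exactly as prescribed by $X_{l+1/2}$. The lemma shows that
these multipoles are the only obstruction to improving the decay.

\begin{lemma}\label{lem.improve}
  Let $0<\alpha<\gamma$, with $\gamma-\frac12\notin\mathbb Z$. Assume
  that $w\in X_\alpha$, that $F=\Box w\in Y_{2\gamma-\alpha}$, and that
  \begin{equation}\label{eq.mean}
    \frac1T\int_0^Tw(t)\,dt\to0\quad\text{in }L^2_{\rm loc}
    \qquad(T\to\infty).
  \end{equation}
  Then $w\in X_\gamma$.
\end{lemma}

\begin{proof}
  The assumptions imply $\vec w\in C_t\HH$ and $F\in Y_\gamma$. By
  \eqref{eq.locstri}, it is enough to prove
  \begin{equation}\label{eq.goal}
    \|\partial w\|_{L^2(Q(t_0,\mu))}\lesssim\mu^{1/2-\gamma},\qquad\mu\geq2.
  \end{equation}
  Let $l_0=\max\{1,\lceil\gamma-\frac12\rceil\}$, so that
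  $\gamma<l_0+\frac12$. The assumptions are preserved by the projection
  on a spherical harmonic of degree $l<l_0$, and by the projection on
  all the degrees $l\geq l_0$. We treat these finitely many components
  separately. With $\psi=rw$, $h=rF$ and $\Lambda=-\Delta_{S^2}$, each of
  them solves
  \begin{equation}\label{eq.psi}
    \psi_{tt}-\psi_{rr}+r^{-2}\Lambda\psi=h .
  \end{equation}

  {\bf Step 1: the degrees $l\geq l_0$.} We use a virial identity whose
  multiplier vanishes to high order at the origin. Fix $a_0$ with
  $2\gamma+1<a_0<2l_0+2$. Let $b:\R\to[0,1]$ be smooth, equal to $1$ on
  $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For small $\vartheta>0$ put
  \begin{equation*}
    a^*(\rho)=a_0\,b(\vartheta\log\rho)^2,\qquad
    \chi^*(\rho)=\exp\Big(-\int_\rho^\infty a^*(s)\frac{ds}s\Big).
  \end{equation*}
  Thus $\chi^*=1$ for $\rho\geq1$, and $\chi^*$ is a multiple of
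  $\rho^{a_0}$ near zero. Let $\lambda(t)=\lambda_0+\nu|t-t_0|$, and set
  $\chi=\chi^*(r/\lambda(t))$ and $a=a^*(r/\lambda(t))$. Then
  \begin{equation}\label{eq.slow}
    r\chi_r=a\chi,\qquad0\leq a\leq a_0,\qquad
    |ra_r|\lesssim\vartheta\sqrt a,\qquad
    |(r\partial_r)^2a|\lesssim\vartheta .
  \end{equation}

  In this step $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to
  $L^2(S^2)$, and unmarked integrals are taken in $r\in(0,\infty)$. For
  small $\theta>0$ let $\beta=(\frac12-\theta)\chi_r$ and
  \begin{equation*}
    M(t)=-\Re\int\langle\psi_t,\chi\psi_r+\beta\psi\rangle .
  \end{equation*}
  Using \eqref{eq.psi} and integrating by parts, which is justified as
  in Section \ref{sec.vir}, we get
  \begin{equation}\label{eq.Mdot}
    \dot M=\mathcal B-\Re\int\langle\psi_t,\chi_t\psi_r+\beta_t\psi\rangle
    -\Re\int\langle h,\chi\psi_r+\beta\psi\rangle,
  \end{equation}
  where
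  \begin{multline*}
    \mathcal B=\int\theta\chi_r\big(\|\psi_t\|^2+\|\psi_r\|^2\big)
    +\Big(\frac\chi r-\theta\chi_r\Big)\frac{\|\Lambda^{1/2}\psi\|^2}{r^2}\\
    +(1-2\theta)\Big(\chi_r\|\psi_r\|^2-\frac14\chi_{rrr}\|\psi\|^2\Big).
  \end{multline*}
  Expanding $\int\chi_r\|\psi_r+\frac{a-2}{2r}\psi\|^2\geq0$ and using
  \eqref{eq.slow}, we find
  \begin{equation*}
    \int\chi_r\|\psi_r\|^2\geq
    \int\Big(\frac{a(a-2)^2}4-C\vartheta\Big)\frac\chi{r^3}\|\psi\|^2 .
  \end{equation*}
  Moreover, $\chi_{rrr}=(a(a-1)(a-2)+O(\vartheta))\chi r^{-3}$. Hence
  \begin{equation*}
    \int\chi_r\|\psi_r\|^2-\frac14\chi_{rrr}\|\psi\|^2\geq
    -\int\Big(\frac{a(a-2)}4+C\vartheta\Big)\frac\chi{r^3}\|\psi\|^2 .
  \end{equation*}
  On $0\leq a\leq a_0<2l_0+2$, the maximum of $a(a-2)/4$ is strictly
  less than $l_0(l_0+1)$, while
  $\|\Lambda^{1/2}\psi\|^2\geq l_0(l_0+1)\|\psi\|^2$. So we can fix
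  $\theta$ and $\vartheta$ small enough to have
  \begin{equation}\label{eq.coercive}
    \mathcal B\geq c\int\chi_r\big(\|\psi_t\|^2+\|\psi_r\|^2\big)
    +\frac\chi{r^3}\big(\|\Lambda^{1/2}\psi\|^2+\|\psi\|^2\big).
  \end{equation}

  The functions $\chi_t$ and $\beta_t$ are supported in
  $r\leq\lambda(t)$. By \eqref{eq.slow},
  \begin{equation*}
    |\chi_t|\leq\nu\chi_r,\qquad
    |\beta_t|\lesssim\nu\sqrt a\,\chi r^{-2}
    =\nu\,\chi_r^{1/2}(\chi r^{-3})^{1/2}.
  \end{equation*}
  For small $\nu$, the second term on the right of \eqref{eq.Mdot} is
  therefore at most $\mathcal B/2$ in absolute value. Since
  $w\in X_\alpha$ and $\lambda(t)\to\infty$, we have $M(t)\to0$ as
  $|t|\to\infty$. Integrating \eqref{eq.Mdot} and using \eqref{eq.sum},
  \begin{equation*}
    \int_\R\mathcal B\,dt\lesssim\iint\chi|F||\partial w|\,dx\,dt
    \lesssim\lambda_0^{-2\gamma}.
  \end{equation*}
  Take $\lambda_0=2e^{1/\vartheta}\mu$. On $Q(t_0,\mu)$ we then have
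  $a=a_0$ and $\chi\gtrsim1$, so \eqref{eq.coercive} gives
  \eqref{eq.goal}.

  {\bf Step 2: one harmonic of degree $l<\gamma-\frac12$.} Now $\psi$
  and $h$ are scalar functions of $(t,r)$, and $\Lambda=l(l+1)$. We solve
  \eqref{eq.psi} inward from $r=\infty$. The Riemann function of this
  equation is $P_l(\xi)$, where $P_l$ is the Legendre polynomial and
  \begin{equation*}
    \xi=\frac{r^2+\rho^2-(t-s)^2}{2r\rho}.
  \end{equation*}
  That is, $P_l(\xi)$ solves the homogeneous equation in $(t,r)$ and
  equals $1$ on the characteristics $|t-s|=\rho-r$. For $r\geq1$ define
  \begin{equation*}
    \widetilde\psi(t,r)=-\frac12\int_r^\infty\int_{|s-t|\leq\rho-r}
    P_l(\xi)\,h(s,\rho)\,ds\,d\rho .
  \end{equation*}
  On the domain of integration $1\leq\xi\leq\rho/r$, and
  \begin{equation*}
    |P_l(\xi)|+r|\nabla_{t,r}P_l(\xi)|\lesssim(\rho/r)^l .
  \end{equation*}
  The integral of $|h|$ over the part of the domain where
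  $\rho\sim\mu'$ is $O(\mu'^{\,1/2-\gamma})$. Since $\gamma>l+\frac12$,
  the integral converges and defines a solution of \eqref{eq.psi}.

  The first derivatives of $\widetilde\psi$ consist of the terms
  $\int_0^\infty h(t\pm s,r+s)\,ds$ and of a term that is
  $O(r^{-1/2-\gamma})$. We estimate the former in $L^2(dr)$ by
  Minkowski's inequality. Uniformly in $t$, this gives
  \begin{equation}\label{eq.tilde}
    |\widetilde\psi(t,r)|\lesssim r^{1/2-\gamma},\qquad
    \|\nabla_{t,r}\widetilde\psi(t)\|_{L^2(\mu,2\mu)}\lesssim\mu^{-\gamma}.
  \end{equation}

  It remains to show that $\psi^0=\psi-\widetilde\psi$ vanishes. It
  solves the homogeneous equation in $r>1$. It satisfies
  \eqref{eq.tilde} with $\alpha$ in place of $\gamma$, by $w\in X_\alpha$
  and the one dimensional Sobolev inequality. Let
  $\Psi=\varphi*_t\psi^0$, where
  $\widehat\varphi\in C_c^\infty(\R\setminus\{0\})$. Since $\varphi$ is
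  the derivative of a Schwartz function, the norms of
  $\Psi,\Psi_t,\Psi_r,\Psi_{tt},\Psi_{tr}$ in $L^2(\mu,2\mu)$ are
  $O(\mu^{-\alpha})$, uniformly in $t$. By the equation, so is the norm
  of $\Psi_{rr}$. Hence
  \begin{equation*}
    m(r):=\sup_t\big(|\Psi_t+\Psi_r|+|\Psi_t-\Psi_r|\big)
  \end{equation*}
  is bounded and tends to zero as $r\to\infty$. The time frequencies of
  $\Psi$ stay in a compact set away from zero, so
  $\sup_t|\Psi|\lesssim m(r)$. Integrating
  \begin{equation*}
    (\partial_t\mp\partial_r)(\Psi_t\pm\Psi_r)=-l(l+1)r^{-2}\Psi
  \end{equation*}
  along the characteristics, from $r=\infty$, we get
  $m(r)\lesssim\int_r^\infty m(\rho)\rho^{-2}d\rho$. By Gronwall's lemma
  $m=0$, and so $\Psi=0$.

  Thus $\psi^0(\cdot,r)$ is bounded and its Fourier transform is
  supported at the origin. It is therefore independent of $t$. The
  equation and the bound $|\psi^0|\lesssim r^{1/2}$ then give
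  $\psi^0=c\,r^{-l}$. Averaging $\psi=\widetilde\psi+c\,r^{-l}$ in time
  and using \eqref{eq.mean}, we find $|c|r^{-l}\lesssim r^{1/2-\gamma}$.
  Hence $c=0$, and \eqref{eq.tilde} gives \eqref{eq.goal}.

  {\bf Step 3: $l=0$ and $\gamma<\frac12$.} This is the only case left.
  Integrate $(\partial_t\mp\partial_r)(\psi_t\pm\psi_r)=h$ along the
  characteristics, from $r=\infty$. There is no contribution from
  infinity, because $w\in X_\alpha$. We obtain
  $\|\nabla_{t,r}\psi(t)\|_{L^2(\mu,\infty)}\lesssim\mu^{-\gamma}$.
  Integrating $\psi_r$ from $r=1$ gives $|\psi|\lesssim r^{1/2-\gamma}$,
  and \eqref{eq.goal} follows.
\end{proof}

\subsection{Unique continuation}
Let $w=U_t$. By Lemma \ref{lem.reg}, $w\in X_{\gamma_0}$. Differentiating
\eqref{eq.wave} in time,
\begin{equation}\label{eq.w}
  |\Box w|\leq|\PP w|+5|U|^4|w| .
\end{equation}
Condition \eqref{eq.mean} holds because $U$ is bounded in $L^6$. If
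$w\in X_\alpha$, then $\Box w\in Y_{\alpha+4\gamma_0}$ by
\eqref{eq.gain}. Lemma \ref{lem.improve} then gives
$w\in X_{\alpha+\gamma_0}$. By iteration,
\begin{equation}\label{eq.infinite}
  w\in X_\gamma\qquad\text{for every }\gamma>0 .
\end{equation}

Next we bound $U$ pointwise. By Kato's inequality,
$-\Delta|U|\leq|w_t|+|\PP U|$ for almost every $t$. Consider the ball
with center $x$ and radius $\rho=\langle x\rangle/4$. By
\eqref{eq.infinite} and \eqref{eq.P}, the right hand side has $L^2$ norm
$O(\rho^{-1-\epsilon})$ on this ball. The local bound for subsolutions
and \eqref{eq.Udecay} give
\begin{equation*}
  |U(t,x)|\lesssim\rho^{-1/2}\rho^{-\epsilon/2}
  +\rho^{1/2}\rho^{-1-\epsilon}\lesssim\jr^{-(1+\epsilon)/2}.
\end{equation*}
Thus \eqref{eq.w} becomes
$|\Box w|\lesssim\jr^{-1-\epsilon}(|\nabla w|+|w|/r)$. With
$\varpi(r)=\min\{r,1/r\}^\epsilon$, this implies
\begin{equation}\label{eq.ineq}
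  r^2|\Box w|^2\leq C_0\,\varpi\,\big(|\nabla w|^2+|w|^2/r^2\big).
\end{equation}

Let $\zeta\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$, and let $T\geq1$.
We apply the Carleman inequality of Theorem \ref{thm.carleman} to
$\zeta(t/T)w$. This is allowed by \eqref{eq.infinite}, since the weight
$e^{2\Phi}$ has polynomial growth. Fix the parameter $\tau$ so large
that the term coming from \eqref{eq.ineq} is absorbed by the left hand
side. The remaining terms are $2T^{-1}\zeta'(t/T)w_t$ and
$T^{-2}\zeta''(t/T)w$. They live on a time interval of length $O(T)$, so
by \eqref{eq.infinite}
\begin{equation*}
  \int_{-T}^T\int_{\R^3}\varpi\,e^{2\Phi}\frac{|w|^2}{r^2}\,dx\,dt
  \leq\frac CT .
\end{equation*}
Letting $T\to\infty$ gives $w\equiv0$. Theorem \ref{thm.rigid} is
proved. \hfill$\square$

\section{Soliton resolution and scattering}\label{sec.res}

\begin{proof}[{\bf Proof of Theorem \ref{thm.main}}]
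Let $u_L$ be given by Theorem \ref{thm.weak}, and let $\Omega$ be the
set of limit points of $\vec u(t)-\vec u_L(t)$ as $t\to+\infty$. The
trajectory is continuous and precompact. Hence $\Omega$ is compact and
connected, and the distance from $\vec u(t)-\vec u_L(t)$ to $\Omega$
tends to zero.

A solution with datum in $\Omega$ stays in $\Omega$ for all $t\in\R$. By
Theorem \ref{thm.rigid} it is stationary. So
$\Omega=\Sigma_u\times\{0\}$ with $\Sigma_u\subset\Sigma$, which is
\eqref{eq.main}. The case $t\to-\infty$ follows by reversing time.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor.scat}}]
Every $\phi\in\Sigma$ satisfies
\begin{equation*}
  \int\big(|\nabla_A\phi|^2+V|\phi|^2+|\phi|^6\big)\,dx=0 .
\end{equation*}
If $H\geq0$, then $\Sigma=\{0\}$, and \eqref{eq.main} says that $u$
scatters.

If $H$ is not nonnegative, the energy of pairs $(\phi,0)$ takes
negative values. It is coercive on $\dot H^1$. It is also weakly lower
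semicontinuous, because $V\in L^{3/2}$. So it has a nonzero minimizer.
This is a stationary solution, and it does not scatter.
\end{proof}

\appendix

\section{A Carleman inequality}\label{sec.app}

The weight below is a convexified power of $r$, of the kind used to
exclude embedded eigenvalues; see \cite[Section 14.7]{hor} and
\cite{kt}. It does not depend on time.

\begin{theorem}\label{thm.carleman}
  Let $\varphi'(s)=2+\tanh(\epsilon s/2)$, $\Phi=\tau\varphi(\log r)$
  and $\varpi=\min\{r,1/r\}^\epsilon$. There are $C$ and $\tau_0$ such
  that, for $\tau\geq\tau_0$,
  \begin{equation}\label{eq.carleman}
    \tau\iint\varpi\,e^{2\Phi}\Big(|\nabla w|^2+\frac{|w|^2}{r^2}\Big)dx\,dt
    \leq C\iint r^2e^{2\Phi}|\Box w|^2\,dx\,dt .
  \end{equation}
  This holds for every $w$ with compact support in $t$ such that
  $\jr^N|\partial w|$ and $\jr^N\Box w$ belong to $L^2(\R^{1+3})$ for
  all $N$.
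\end{theorem}

\begin{proof}
  The weight $e^{\Phi}$ is bounded near $r=0$ and grows polynomially.
  Cutting off near $r=0$ and $r=\infty$, and then mollifying, we may
  assume that $w\in C_c^\infty(\R\times(\R^3\setminus\{0\}))$.

  Let $s=\log r$, $v=e^\Phi r^{1/2}w$ and $K=\frac14-\Delta_{S^2}$.
  Primes denote derivatives in $s$. Norms and integrals refer to
  $ds\,d\omega\,dt$, with $\omega\in S^2$. We have
  $-e^\Phi r^{5/2}\Box w=(\mathcal S+\mathcal A)v$, where
  \begin{equation*}
    \mathcal S=\partial_s^2+\Phi'^2-K-e^{2s}\partial_t^2,\qquad
    \mathcal A=-2\Phi'\partial_s-\Phi''
  \end{equation*}
  are symmetric and antisymmetric respectively. The integral on the
  right of \eqref{eq.carleman} is
  $I=\|(\mathcal S+\mathcal A)v\|^2$. Computing the commutator
  $[\mathcal S,\mathcal A]$ gives
  \begin{equation*}
    I\geq\|\mathcal Sv\|^2+\int4\Phi''|v_s|^2
    +(4\Phi'^2\Phi''-\Phi'''')|v|^2+4\Phi'e^{2s}|v_t|^2 .
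  \end{equation*}
  Here $\tau\leq\Phi'\leq3\tau$, $\Phi''\approx\tau\varpi$ and
  $|\Phi''''|\lesssim\Phi''$. For large $\tau$, therefore,
  \begin{equation*}
    \|\mathcal Sv\|^2+\int\Phi''\big(|v_s|^2+\tau^2|v|^2+e^{2s}|v_t|^2\big)
    \lesssim I .
  \end{equation*}
  Pairing $\mathcal Sv$ with $\Phi''v$ controls the angular
  derivatives:
  \begin{equation*}
    \int\Phi''|K^{1/2}v|^2\leq\|\mathcal Sv\|\|\Phi''v\|
    +C\int\Phi''\big(\tau^2|v|^2+e^{2s}|v_t|^2\big)\lesssim I .
  \end{equation*}
  Finally, $dx=r^3\,ds\,d\omega$ and
  \begin{equation*}
    e^{2\Phi}r^3\Big(|\nabla w|^2+\frac{|w|^2}{r^2}\Big)
    \lesssim|v_s|^2+|\nabla_\omega v|^2+\tau^2|v|^2 .
  \end{equation*}
  This proves \eqref{eq.carleman}.
\end{proof}

\end{document}
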